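\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{parskip}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Hom}{\mathcal{H}om}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
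\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\g}{\mathfrak{g}}

\begin{document}
\title{Rationality of Baum--Bott residues above twice the codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Baum--Bott residues of a singular holomorphic foliation of codimension $q$ on a projective manifold have rational intersection numbers in every degree greater than $2q$. No assumption is made on the singularities, and the bound is optimal for every $q$. The proof uses a blow-up of the foliation which is available after reduction modulo a prime.
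\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $M$ be a complex manifold of dimension $n$. A singular holomorphic foliation of codimension $q$ on $M$ is a coherent subsheaf $\cF\subseteq TM$, stable under the Lie bracket, whose normal sheaf $N=TM/\cF$ is torsion free of rank $q$. Its singular set is the locus where $N$ is not locally free. Let $\varphi\in\Q[c_1,c_2,\dots]$ be homogeneous of degree $\ell$, where $\deg c_i=i$ and $q<\ell\le n$. By Bott's vanishing theorem, the class $\varphi(N)$ is concentrated on the singular set. Baum and Bott \cite{BB} attached to each compact connected component $Z$ of this set a residue
$$\Res_\varphi(\cF,Z)\in H_{2n-2\ell}(Z,\C).$$
If $M$ is compact, then the sum of the residues is Poincar\'e dual to $\varphi(N)$. For $\ell=q+1$ the individual residues can vary continuously with $\cF$. For $\ell>q+1$ they are invariant under deformations, and Baum and Bott conjectured that they are rational \cite[p.~287]{BB}.

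Characteristic classes of singular foliations are naturally studied on a blow-up, on which the foliation becomes a vector bundle. Mohsen \cite{Moh} constructed such a blow-up for every smooth singular foliation, and proposed to use it to define characteristic classes. In the holomorphic setting, the Nash blow-up was applied to the rationality conjecture by Sert\"oz \cite{Ser} and by Brasselet and Suwa \cite{BS}. It changes the residues by rational classes, so it reduces the conjecture to a question on vector bundles. Suwa \cite{Suw} proved rationality for a class of residues of foliations of complete intersection type. Corr\^ea and Seade \cite{CSe} proved it under additional hypotheses on the foliation near $Z$. See also \cite{CSu,Bar} for other recent work on the conjecture.

In this article we determine, in every codimension and for arbitrary singularities, the degrees in which residues on projective manifolds always have rational intersection numbers. The following example shows that the answer depends on $q$ in a different way from the one conjectured.

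\begin{ex}\label{ex:intro}
The residue of $c_1^2$ for the vector field $\lambda w_1\partial_{w_1}+w_2\partial_{w_2}$ at the origin of $\C^2$ is $2+\lambda+\lambda^{-1}$. Let the same vector field act on the fibers of a sum of two line bundles over an abelian surface. Generically, it can be completed to a foliation of dimension $2$ only when $\lambda$ is a root of a quadratic equation determined by the line bundles. This makes the residues rigid, but it does not make them rational. In Section \ref{sec:examples} we obtain in this way a foliation with $n=4$, $q=2$ and
$$\Res_{c_1^4}(\cF,Z)=-8-6\sqrt2 .$$
\end{ex}

Our main result is that irrational values disappear as soon as $\ell>2q$. We call a cohomology class \emph{algebraic} if it is a rational linear combination of classes of subvarieties.

\begin{thmx}\label{thm:main}
Let $\cF$ be a singular holomorphic foliation of codimension $q$ on a projective manifold $M$ of dimension $n$. Let $Z$ be a connected component of its singular set, $\varphi\in\Q[c_1,c_2,\dots]$ a homogeneous polynomial of degree $\ell$, and $\gamma\in H^{2n-2\ell}(M,\Q)$ an algebraic class.
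\begin{enumerate}
\item If $\ell>2q$, then $\langle\Res_\varphi(\cF,Z),\gamma\rangle$ is a rational number.
\item If $\ell>q+1$, then $\langle\Res_\varphi(\cF,Z),\gamma\rangle$ is an algebraic number.
\item The bound in part 1 is optimal: for all $n,q,\ell$ with $q<\ell\le\min(2q,n)$, there are examples in which $\langle\Res_{c_1^\ell}(\cF,Z),\gamma\rangle$ is irrational.
\end{enumerate}
\end{thmx}

The substance of the theorem is part 1. Part 2 is a consequence of rigidity, and part 3 is an elementary computation. Two restrictions should be kept in mind.
\begin{itemize}
\item The method is arithmetic, and gives no information on non algebraic manifolds.
\item For $\ell=n$ the residue is a number, and part 1 is the full assertion of the conjecture. For $\ell<n$ we obtain rationality against algebraic classes. We do not prove that the homology class itself is always rational.
\end{itemize}

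To prove part 1 we show that the residue lies in $\F_p$ modulo almost every prime $p$. This is the strategy used by Katz \cite{Kat} for the exponents of a connection with nilpotent $p$-curvature, but here there is no hypothesis on $p$-curvature. (For foliations which are closed under $p$-th powers, a Bott vanishing theorem in the Chow ring is proved in \cite{FMST}.) In characteristic $p$, the normal sheaf has an invariant flag at the generic point. The closure of this flag is a second blow-up of $M$. On it we write a primitive of $\varphi(N)$ which is annihilated by any $q+1$ contractions with $p$-th powers of vector fields of $\cF$. Under the Cartier isomorphism, these contractions count directions along the leaves. A form of degree $\ell$ has at least $\ell-q$ such directions, which is the origin of the inequality $\ell>2q$.

\paragraph{Applications.} Taking $\ell=n$, we see that \emph{on a projective manifold, all Baum--Bott residues of top degree are rational as soon as the dimension of the leaves exceeds their codimension}. More generally, the conjecture holds in degree $\ell>2q$ whenever $H^{2n-2\ell}(Z,\Q)$ is spanned by restrictions of algebraic classes. If $M$ is a flag manifold or a toric manifold, then the image in $H_*(M,\C)$ of every residue of degree $\ell>2q$ is rational.

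At the cost of one degree, the result holds for any vector bundle with a flat meromorphic connection along the leaves, see Theorem \ref{thm:bundles}. The bound does not depend on the rank of the bundle. This applies to the normal bundle of an invariant submanifold, and so to the residues of Camacho--Sad type defined by Lehmann \cite{Leh}.

\paragraph{Structure of the article.} In Section \ref{sec:residues} we pass to vector bundles and define their residues over any field. In Section \ref{sec:blowup} we construct the blow-up in characteristic $p$ and the primitive. In Section \ref{sec:cartier} we prove that the residue is fixed by the Cartier operator. Theorem \ref{thm:main} is deduced in Section \ref{sec:char0}.

\section{Residues of foliated bundles}\label{sec:residues}

Throughout, $M$ is a smooth connected projective variety of dimension $n$ over an algebraically closed field $k$. We fix a proper closed subset $S\subseteq M$, a subset $Z\subseteq S$ which is open and closed in $S$, and an involutive algebraic subbundle $\cF\subseteq TU$ of corank $q$, where $U=M\setminus S$. We write $N=TU/\cF$.

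\subsection{Reduction to vector bundles}

\begin{dfn}
A \emph{foliated bundle} is a vector bundle $E$ on $M$, together with a flat algebraic connection on $E_{|U}$ along $\cF$. We call it \emph{normal} if $E_{|U}$ is isomorphic to $N$ with its Bott connection.
\end{dfn}

\paragraph{Residues.} Let $k=\C$ and $\deg\varphi=\ell>q$. Let $\Sigma$ be the union of two small disjoint compact neighbourhoods of $Z$ and of $S\setminus Z$. Choose a smooth connection $\nabla$ of type $(1,0)$ on $E$ which extends the given one outside the interior of $\Sigma$. There its curvature lies in the ideal generated by $N^*$, so the form $\varphi(\nabla)$ is supported in $\Sigma$. The part supported near $Z$ defines $\Res_\varphi(E,Z)\in H_{2n-2\ell}(Z,\C)$.

\begin{theorem}\label{thm:bundles}
Let $k=\C$, let $E$ be a foliated bundle, and let $\gamma\in H^{2n-2\ell}(M,\Q)$ be algebraic.
\begin{enumerate}
\item If $\ell>2q+1$, or if $\ell>2q$ and $E$ is normal, then $\langle\Res_\varphi(E,Z),\gamma\rangle$ is a rational number.
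\item If $\ell>q+1$, then $\langle\Res_\varphi(E,Z),\gamma\rangle$ is an algebraic number.
\end{enumerate}
\end{theorem}

\paragraph{The Nash blow-up.} Suppose that $\cF$ comes from a singular holomorphic foliation with singular set $S$. It is algebraic by GAGA. Let $\pi:\widetilde M\to M$ be a projective resolution of the closure of $\{(\cF_x,x):x\in U\}$ in the Grassmann bundle of $TM$, chosen to be an isomorphism over $U$. The tautological quotient bundle is a normal foliated bundle $E$ on $\widetilde M$. The following is a form of the comparison theorem of \cite{Ser,BS}.

\begin{prop}\label{prop:nash}
The class $\Res_\varphi(\cF,Z)-\pi_*\Res_\varphi(E,\pi^{-1}Z)$ is rational.
\end{prop}
\begin{proof}
Extend the Bott connection to a connection of type $(1,0)$ on $N$. Its form $\varphi$ vanishes, so its Cheeger--Simons character \cite{ChS} is a class $\hat\varphi\in H^{2\ell-1}(U,\C/\Q)$. Each of the two residues is represented by the form $\varphi$ of a virtual bundle with connection which, outside a neighbourhood of the singular set, is equivalent to $N$ with this connection. The integral of such a form over a relative cycle is congruent modulo $\Q$ to the value of $\hat\varphi$ on the boundary. Hence, modulo rational classes, both residues are boundaries of the Poincar\'e dual of $\hat\varphi$ in Borel--Moore homology. The boundary map commutes with $\pi_*$.
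\end{proof}

Thus Theorem \ref{thm:bundles} implies parts 1 and 2 of Theorem \ref{thm:main}.

\begin{rem}
If $\varphi=\varphi_1\varphi_2$ and both factors have degree greater than $q$, then rationality is formal. Indeed, choose a rational class $u$ with support in $Z$ which lifts $\varphi_1(E)$ near $Z$. Then $\Res_\varphi=u\cdot\Res_{\varphi_2}=u\cdot\varphi_2(E)$. This argument does not apply to $c_1^{2q+1}$, to $c_q^3$, or to the Chern character of a bundle of large rank.
\end{rem}

\subsection{Residues over an arbitrary field}

We now describe the residue in Hodge cohomology. Over $\C$, such localisations are studied in \cite{ABST}.

\paragraph{Classes with support.} Let $C$ be a complex of sheaves on $M$, bounded below, and let $z$ be a global cocycle. Suppose that we are given a quasi-isomorphism $C_{|U}\to C_1$, and a section $\beta$ of $C_1$ over $U$ whose differential is the image of $z$. Since $R\Gamma_S(M,C)$ is the shifted cone of $R\Gamma(M,C)\to R\Gamma(U,C_1)$, we obtain a class
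$$[z,\beta]_{C_1}\in\mathbb H^*_S(M,C).$$
By computing with Godement resolutions, one sees that it is natural for commutative squares of complexes. If $z_{|U}$ lies in an acyclic subcomplex $C_0\subseteq C_{|U}$, then we call $[z,0]_{C/C_0}$ the \emph{localisation of $z$ by $C_0$}. It does not change if $C_0$ is replaced by a larger acyclic subcomplex.

\paragraph{Koszul complexes.} Consider a principal bundle over $M$, with an invariant involutive lift of $\cF$ over $U$. Let $\g$ be its adjoint bundle, and let $\cB=\Lambda^\bullet\cB^1$ be the sheaf on $M$ of invariant forms on the total space. One has an exact sequence
$$0\to\Omega^1_M\to\cB^1\to\g^*\to0 .$$
The map $\cB^1\to\g^*$ extends to a derivation $\kappa$ of $\cB\otimes\Sym\g^*$ which vanishes on $\g^*$. We place $\g^*$ in degree $2$, and consider the complexes
$$K_m=\Big(\bigoplus_i\cB^{m-i}\otimes\Sym^i\g^*,\ \kappa\Big).$$
Over $U$, let $\cB^1_\cF\subseteq\cB^1$ be the annihilator of the lift of $\cF$, and let $I$ be the ideal generated by $\cB^1_\cF$ and $\g^*$. We use the same letter for the ideal of $\cB$ generated by $\cB^1_\cF$, and for the ideal of $\Omega_U$ generated by $N^*$.

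\begin{lem}\label{lem:koszul}
The inclusions $\Omega^m[-m]\to K_m$ over $M$, and $I^a\Omega^m[-m]\to I^aK_m$ over $U$, are locally $\cO$-linear homotopy equivalences. In particular $I^aK_m$ is acyclic for $a>q$. Here $I^aK_m$ denotes $I^a\cap K_m$, and similarly for $I^a\Omega^m$.
\end{lem}
\begin{proof}
Locally, lift a basis $s_1,s_2,\dots$ of $\g^*$ to sections $\theta_1,\theta_2,\dots$ of $\cB^1$, taken in $\cB_\cF^1$ if we are over $U$. Then $\cB\otimes\Sym\g^*=\Omega\otimes\Lambda(\theta)[s]$ with $\kappa\theta_i=s_i$. The homogeneous components of positive degree of the Koszul complex $\Lambda(\theta)[s]$ are contractible.
\end{proof}

Take the frame bundle of a foliated bundle $E$, and let $\varphi$ have integer coefficients and degree $\ell>q$. As a polynomial function on $\g=\End E$, it is a global cocycle of $K_\ell$. We denote its localisation by $I^\ell K_\ell$ by
$$\rho_\varphi(E)\in H^\ell_S(M,\Omega^\ell).$$
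Let $\rho_Z\in H^\ell(M,\Omega^\ell)$ be the image of its component supported in $Z$.

\paragraph{Fundamental classes.} Let $V$ be an irreducible subvariety of codimension $m$ in a smooth variety. For a vector bundle $W$, the local cohomology sheaves $\cH^i_V(W)$ vanish for $i<m$, and a section of $\cH^m_V(W)$ is determined by its germ at the generic point of $V$. The fundamental class $[V]$ is the global section of $\cH^m_V(\Omega^m)$ which is given near a smooth point of $V$, in terms of local equations $g_1,\dots,g_m$, by
\begin{equation}\label{eqn:fundamental}
[V]=\frac{dg_1\wedge\dots\wedge dg_m}{g_1\cdots g_m},
\end{equation}
up to a sign convention; see \cite[Section 3.1]{CR}. It defines a class in $H^m(\Omega^m)$. The class $[\mathrm{pt}]$ of a point is independent of the point and is a basis of $H^n(M,\Omega^n)$. For $V\subseteq M$ of dimension $\ell$, we define $c(E,\varphi,Z,V)\in k$ by
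\begin{equation}\label{eqn:c}
\rho_Z\cup[V]=c(E,\varphi,Z,V)\,[\mathrm{pt}].
\end{equation}

\begin{prop}\label{prop:comparison}
If $k=\C$, then $\langle\Res_\varphi(E,Z),[V]\rangle=\pm c(E,\varphi,Z,V)$, with a sign depending only on $n$ and $\ell$.
\end{prop}
\begin{proof}
We tensor $K_\ell$ with the Dolbeault complex. The connection $\nabla$ is a smooth splitting $\theta:\g^*\to\cB^1$, and $\bar\partial\theta$ is, up to sign, the $(1,1)$ part of its curvature. Regard $\theta$ and the identity $s$ of $\g^*$ as elements with values in $\g$. Then $(\bar\partial+\kappa)\theta=\bar\partial\theta+s$. Writing $\varphi$ for its polarisation, we get
$$\varphi(s)-\varphi(-\bar\partial\theta)=(\bar\partial+\kappa)\sum_{i=0}^{\ell-1}\varphi\big((-\bar\partial\theta)^i,\theta,s^{\ell-1-i}\big).$$
Outside $\Sigma$ the splitting takes values in $\cB^1_\cF$, so the sum on the right takes values in $I^\ell K_\ell$. Hence, in cohomology with support in $\Sigma$, the class $\rho_\varphi(E)$ is represented by $\varphi(-\bar\partial\theta)$. This is $\pm(2\pi i)^\ell$ times the $(\ell,\ell)$ part of $\varphi(\nabla)$, which is the only part contributing to an integral over $V$. The classes $[V]$ and $[\mathrm{pt}]$ are $\pm(2\pi i)^{n-\ell}$ and $\pm(2\pi i)^n$ times the topological ones, so the powers of $2\pi i$ cancel in \eqref{eqn:c}.
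\end{proof}

\section{Blow-up in positive characteristic}\label{sec:blowup}

In this section and the next, $E$ is a foliated bundle of rank $e$, the polynomial $\varphi$ has integer coefficients, and $k$ has characteristic $p>\max(\ell,e,2)$. We put
\begin{equation}\label{eqn:j}
j=\begin{cases}q&\text{if $E$ is normal,}\\ q+1&\text{otherwise,}\end{cases}\qquad\text{and we assume that}\quad \ell>q+j .
\end{equation}
On a smooth variety we write $\cO'\subseteq\cO$ for the sheaf of $p$-th powers. If $W$ is an $\cO$-module, then $W'$ is the $\cO'$-module obtained by transport along the Frobenius isomorphism $\cO\simeq\cO'$. Thus $p$-linear maps on $W$ are $\cO'$-linear maps on $W'$.

For a vector field $v$, let $v^p$ be its $p$-th power as a derivation. If $u,v$ are sections of $\cF$ and $g$ is a function, then the formulas of Jacobson and Hochschild give
\begin{equation}\label{eqn:pth}
[u,v^p]\equiv0,\qquad(u+v)^p\equiv u^p+v^p,\qquad(gv)^p\equiv g^pv^p\pmod{\cF}.
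\end{equation}
The same holds for any involutive lift of $\cF$. Locally $\cF$ has a commuting frame $v_1,\dots,v_r$: choose functions $x_1,\dots,x_r$ whose differentials give a frame of $\cF^*$, and take the dual frame.

\subsection{Invariant flags}

Let $f:P\to M$ be the bundle of complete flags of $E$, and let $\delta$ be the dimension of its fibers. Let $L_1,\dots,L_e$ be the successive quotients of the tautological flag. Put $U_P=f^{-1}U$ and $S_P=f^{-1}S$. The connection lifts $\cF$ to an involutive subbundle of $TU_P$, still denoted $\cF$, whose conormal bundle $N_P^*$ has rank $q+\delta$. The $L_a$ are foliated bundles on $P$.

\begin{prop}\label{prop:flag}
There is an irreducible subvariety $Y\subseteq P$, to which $\cF$ is tangent, such that $Y\to M$ is generically finite of degree prime to $p$. If $E$ is normal, then one can suppose that $Y\to M$ is birational and that each $L_{a|Y}$ has a nonzero horizontal rational section.
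\end{prop}
\begin{proof}
We work over $\K=k(M)$. It is enough to find a suitable invariant flag over an extension of $\K$, and to take for $Y$ its closure. Let $\cG$ be the $\K$-span of the commuting derivations $v_i^{p^m}$, $m\ge0$. It is closed under brackets and $p$-th powers. We use Jacobson's theorem \cite[Chapter IV, Section 8]{Jac}: $\cG$ is the space of all derivations over its field of constants $\K_0$, and its restricted enveloping algebra is $\End_{\K_0}\K$. In particular, a vector space with a flat connection along $\cG$ of zero $p$-curvature is spanned by horizontal vectors.

Suppose that $E$ is normal. The subspace $\cG/\cF\subseteq N$ is spanned by the classes of the $v_i^{p^m}$, which are horizontal. The dual of the quotient $TM/\cG$ is spanned by the forms $dg$ with $g\in\K_0$, which are horizontal. Choosing horizontal bases of the subspace and of the quotient gives the required flag.

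In general, let $\K_1$ be the fixed field of a Sylow pro-$p$ subgroup of the absolute Galois group of $\K$. Its finite subextensions have degree prime to $p$, every polynomial over $\K_1$ of degree less than $p$ splits, and derivations of $\K$ extend uniquely to $\K_1$. It suffices to show that a simple subquotient $E_1$ of $E\otimes\K_1$ has dimension $1$.

The characteristic polynomial of a horizontal endomorphism of $E_1$ has coefficients annihilated by $\cF$. Its roots have multiplicity less than $p$, so they are also annihilated by $\cF$. The eigenspaces are therefore invariant, and the endomorphism is a scalar.

Among the commuting operators $\nabla_{v_i}^{p^m}$ on $E_1$, choose $\nabla_1,\nabla_2,\dots$, including all the $\nabla_{v_i}$, whose underlying derivations $u_1,u_2,\dots$ form a basis of $\cG$. They define a flat connection along $\cG$. Write $u_a^p=\sum_b g_{ab}u_b$. The $g_{ab}$ are constants of $\cG$, because all these derivations commute. So the $p$-curvatures $\nabla_a^p-\sum_b g_{ab}\nabla_b$ are horizontal endomorphisms, hence scalars. It follows that $\End E_1$ has zero $p$-curvature. By Jacobson's theorem over $\K_1$, it is spanned by horizontal endomorphisms. Thus $\dim E_1=1$.
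\end{proof}

The variety $Y$ may be singular. We will work on the smooth variety $P$, with the class $[Y]$ as a coefficient. Let $\cY=\cH^\delta_Y(\cO'_P)$, so that $\cH^\delta_Y(W)=W\otimes_{\cO'}\cY$ for every locally free $\cO'$-module $W$. The following properties hold at smooth points of $Y$ by \eqref{eqn:fundamental}, hence everywhere.
\begin{itemize}
\item The section $[Y]$ of $\Omega_P^\delta\otimes\cY$ is closed and fixed by the Cartier operator.
\item It is annihilated by contraction with any vector field tangent to $Y$. This applies to $v$ and $v^p$ for $v\in\cF$. In particular $[Y]\in\Lambda^\delta N_P^*\otimes\cY$ over $U_P$.
\item If the pull-back of a form $\alpha$ to $Y$ is generically zero, then $\alpha\wedge[Y]=0$.
\end{itemize}
They remain true after pull-back by a smooth map.

\paragraph{Splitting of the residue.} From now on, $\cB$, $K_m$ and $I$ refer to the principal $\mathbb G_m^e$-bundle $L\to P$ of frames of $L_1,\dots,L_e$. Let $i_1,\dots,i_e$ be the contractions with the generators of the action. Then $\Sym\g^*=\cO[s_1,\dots,s_e]$ and $\kappa=\sum_a s_ai_a$. We write $\varphi(s)$ for $\varphi$ expressed in Chern roots, and we put
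$$w=\ell+\delta,\qquad B=\cB\otimes_{\cO'}\cY,\qquad z=\varphi(s)\,[Y].$$
Then $z$ is a global cocycle of $K_w\otimes\cY$. Over $U_P$ it lies in $I^wK_w\otimes\cY$, which is acyclic by Lemma \ref{lem:koszul} since $w>q+\delta$. Let
$$\rho\in H^\ell_{S_P}(P,\Omega^w\otimes\cY)$$
be its localisation.

\begin{prop}\label{prop:splitting}
One has $\rho=\pm f^*\rho_\varphi(E)\wedge[Y]$.
\end{prop}
\begin{proof}
The frame bundle of $E$ is also a principal bundle over $P$ under the group of upper triangular matrices, and $L$ is its quotient by the unipotent radical. Let $K_w^{\triangle}$ be the Koszul complex of this principal bundle. Pull-back followed by multiplication by $[Y]$ maps the complex $K_\ell$ of $E$ to $K^\triangle_w\otimes\cY$. Pull-back from $L$ gives a quasi-isomorphism $K_w\otimes\cY\to K^\triangle_w\otimes\cY$. The images of $\varphi$ and $z$ are equal, because the value of $\varphi$ on a triangular matrix depends only on the diagonal. Both acyclic subcomplexes are mapped into $I^wK^\triangle_w\otimes\cY$. The result follows by naturality.
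\end{proof}

\subsection{The space of connections}

Let $C$ be a complex in nonnegative degrees, with operators $i_1,\dots,i_e$ of degree $-1$ which anticommute with each other and with the differential $d$. Its Cartan complex is
$$\widetilde C=C[s_1,\dots,s_e],\qquad D=d+\sum_as_ai_a,\qquad\deg s_a=2 .$$
Thus $z$ is a global cocycle of $\widetilde B$. We will write a primitive of $z$ over $U_P$ using connections. In characteristic $p$, a connection which is invariant along the leaves need not exist, even locally. We therefore use the universal one.

Let $\cC\to U_P$ be the affine bundle of splittings of $\cB^1_\cF\to\g^*$, and let $X=L\times_{U_P}\cC$. The Lie derivative is a flat connection on $\cB^1_\cF$ along $\cF$, so $\cF$ lifts to $\cC$ and to $X$. For $v\in\cF$ we write $i_v$ and $\cL_v$ for the contraction and the Lie derivative along its lift, and we put $\iota_v=i_{v^p}$. A form is called \emph{basic} if it is annihilated by all $i_v$ and $\cL_v$. The tautological connection forms $\theta_1,\dots,\theta_e$ on $X$ are basic, and $i_a\theta_b$ is $1$ if $a=b$ and $0$ otherwise.

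Let $\cB_+$ be the sheaf on $U_P$ of $\mathbb G_m^e$-invariant forms on $X$ which have degree at most $\ell$ in the affine coordinates of $\cC$ and their differentials. It is a bounded complex of vector bundles. It is stable under $i_a$, $i_v$ and $\iota_v$, since $v$ and $v^p$ preserve the affine functions on $\cC$. Put $B_+=\cB_+\otimes_{\cO'}\cY$.

The complexes $\widetilde B$ and $\widetilde B_+$ have two filtrations by subcomplexes. The filtration $\Fil^a$ is given by the powers of the ideal generated by $\cB^1$ and $s_1,\dots,s_e$. Over $U_P$, the filtration $I^a\subseteq\Fil^a$ is given by the powers of the ideal generated by $\cB^1_\cF$ and $s_1,\dots,s_e$.

\begin{lem}\label{lem:poincare}
Over $U_P$, the inclusions $B\to B_+$ and $\Fil^w\widetilde B\to\Fil^w\widetilde B_+$ are quasi-isomorphisms, and the complexes $I^w\widetilde B$ and $I^w\widetilde B_+$ are acyclic.
\end{lem}
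\begin{proof}
Locally, each complex with an index $+$ is the tensor product of the corresponding complex without it and the complex of polynomial forms of degree at most $\ell$ on an affine space. The latter is a resolution of $k$, because $\ell<p$. The filtration $\Fil$ on $I^w\widetilde B$ is finite in each degree. Its graded pieces $I^wK_m\otimes\cY$ are acyclic by Lemma \ref{lem:koszul}.
\end{proof}

\begin{dfn}
We denote by $G\subseteq B_+$ the subsheaf of basic sections which are annihilated by every product $\iota_{v_0}\cdots\iota_{v_j}$, where $v_0,\dots,v_j$ are local sections of $\cF$.
\end{dfn}

\begin{theorem}\label{thm:primitive}
There is a section $\beta$ of $I^w\widetilde B_+$ over $U_P$ such that $D\beta=z$ and $\beta\in G[s_1,\dots,s_e]$.
\end{theorem}
\begin{proof}
Let $y_a=d\theta_a$. Then $D\theta_a=y_a+s_a$ and $Dy_a=0$. Locally $\theta_a$ is the sum of a fixed connection form which extends the connection along $\cF$, and of a combination of sections of $N_P^*$. By flatness, $y_a$ lies in the ideal generated by $N_P^*$. Since $[Y]\in\Lambda^\delta N_P^*\otimes\cY$, the product of $[Y]$ with any $q+1$ of the $y_a$ is zero.

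For a monomial $s_{a_1}\cdots s_{a_\ell}$ we take
$$\beta=\sum_{m=1}^{\ell}(-y_{a_1})\cdots(-y_{a_{m-1}})\,\theta_{a_m}\,s_{a_{m+1}}\cdots s_{a_\ell}\wedge[Y],$$
and we extend linearly to $\varphi(s)$. The sum telescopes, so $D\beta=z$. Clearly $\beta\in I^w\widetilde B_+$. Its coefficients are basic, and they are sums of terms $\theta_{a_0}y_{a_1}\cdots y_{a_m}\wedge[Y]$ with $m\le q$.

Put $\mu_a(v)=\iota_v\theta_a$. By \eqref{eqn:pth}, this function is $p$-linear in $v$ and is annihilated by $\cF$. Since $\cL_{v^p}\theta_a=\cL_v^p\theta_a=0$, we have
$$\iota_vy_a=-d\mu_a(v),\qquad\iota_u\,d\mu_a(v)=u^p(\mu_a(v))=0,\qquad\iota_v[Y]=0 .$$
So each factor $\theta_a$ or $y_a$ survives at most one contraction, and $q+2$ contractions annihilate $\beta$. This proves the theorem if $j=q+1$.

Suppose now that $E$ is normal. Regard $\mu_a$ as a function with values in $\cF'^*$. We have to prove that the $\Lambda^{q+1}\cF'^*$-valued form
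\begin{equation}\label{eqn:mu}
\mu_{a_0}\wedge d\mu_{a_1}\wedge\dots\wedge d\mu_{a_q}
\end{equation}
vanishes on the part of $X$ which lies over the generic point of $Y$. We identify $k(Y)$ with $\K=k(M)$, and $\cF$ with its generic fiber. Let $\cF_1$ be the $\K$-span of $\cF$ and of the $v^p$ with $v\in\cF$, and let $m=\dim\cF_1/\cF$. The maps $v\mapsto\omega(v^p)$, for $\omega\in N^*$, form a subspace $W\subseteq\K\otimes_{\K^p}\cF'^*$ of dimension $m$. For $u\in\cF$, Eqn.~\eqref{eqn:pth} gives $u(\omega(v^p))=(\cL_u\omega)(v^p)$. Hence $W$ is stable under differentiation by $u$, therefore by $u^p$, and therefore by all of $\cF_1$. In other words
$$dW\subseteq\Omega^1\otimes W+\cF_1^\perp\otimes\cF'^*,\qquad\dim\cF_1^\perp=q-m .$$

By Proposition \ref{prop:flag}, $L_{a|Y}$ has a rational fiber coordinate $g_a$ which is annihilated by $\cF$, hence by all $v^p$. The form $\theta_a-d\log g_a$ is a combination of elements of $N^*$. So $\mu_a$ takes its values in $W$. Each of the $q+1$ factors of \eqref{eqn:mu} is thus a sum of terms which contain either an element of $W$ or a $1$-form in $\cF_1^\perp$. A nonzero product contains at most $m$ terms of the first kind and at most $q-m$ of the second. Hence \eqref{eqn:mu} is zero.
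\end{proof}

\section{The Cartier operator}\label{sec:cartier}

The Cartier isomorphism $\cH^m(\Omega)\simeq(\Omega^m)'$ is multiplicative, and sends the class of $d\log g$ to $(d\log g)'$; see \cite[Theorem 7.2]{Kat}. Locally $\cB=\Omega\otimes\Lambda(d\log g_1,\dots,d\log g_e)$, where the $g_a$ are fiber coordinates on $L$. We therefore get isomorphisms, compatible with the operators $i_a$,
\begin{equation}\label{eqn:cartier}
\cH^m(B)\simeq(\cB^m)'\otimes\cY .
\end{equation}
Over $U_P$ this is also $\cH^m(B_+)$.

\subsection{Contractions on the de Rham complex}

In this subsection all sheaves are on $U_P$. For $v\in\cF$ put
$$h_v=\cL_v^{p-1}i_v-\iota_v .$$
This operator anticommutes with $d$, and it is equal to $-\iota_v$ on basic forms. It appears in \cite{BK}, as does the following lemma, whose proof we recall.

\begin{lem}\label{lem:BK}
Under \eqref{eqn:cartier}, the operator $-h_v$ induces the contraction with $v'$.
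\end{lem}
\begin{proof}
Let $\alpha,\alpha_1$ be closed forms. Since $\binom{p-1}{m}\equiv(-1)^m$, the failure of the Leibniz rule for $h_v(\alpha\wedge\alpha_1)$ is
$$\pm\, d\sum_{m=0}^{p-2}(-1)^m\,\cL_v^mi_v\alpha\wedge\cL_v^{p-2-m}i_v\alpha_1 .$$
So $h_v$ is an $\cO'$-linear derivation in cohomology. On generators, Jacobson's formula gives $h_v(d\log g)=-(v(g)/g)^p$.
\end{proof}

The forms of degree $m$ which are annihilated by any $j+1$ contractions with $\cF$ are those of $I^{m-j}\cB^m$. By Lemma \ref{lem:BK}, the class of a closed section of $G$ lies in $(I^{m-j}\cB^m)'\otimes\cY$. We need a version of this fact for complexes.

\begin{theorem}\label{thm:quotient}
There are a complex $\cM$ in nonnegative degrees, with operators $i_1,\dots,i_e$ as above, and a morphism $B_+\to\cM$ commuting with these operators, such that
\begin{enumerate}
\item the morphism vanishes on $G$;
\item the induced map $\cH^m(B_+)\to\cH^m(\cM)$ is surjective, with kernel $(I^{m-j}\cB^m)'\otimes\cY$.
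\end{enumerate}
\end{theorem}

The difficulty is that $h_v$ is not linear in $v'$. We will replace $B_+$ by a quasi-isomorphic complex on which the exterior algebra $\Lambda=\Lambda^\bullet_{\cO'}\cF'$ acts, with $\cF'$ in degree $-1$. The construction is modelled on the homotopy operators of a complete intersection \cite{Eis}.

\begin{proof}
Let $\cD$ be the sheaf of crystalline differential operators, that is, the enveloping algebra of the tangent Lie algebroid. We use the following facts from \cite[Sections 1.2 and 1.3]{BMR}. The graded algebra of $\cD$ is $\Sym TU_P$. Operators of order less than $p$ act faithfully on functions. If $\zeta(v)$ is the $p$-th power of $v$ in $\cD$ minus the vector field $v^p$, then $\zeta(v)$ is central, is $p$-linear in $v$, and acts by zero on functions. Signs in complexes of homomorphisms follow the Koszul rule.

Let $\cS=\cD\otimes_\cO\cB_+^*$ be the sheaf of crystalline operators from $\cB_+$ to $\cO$. Operators of order at most one on $\cB_+$ lift uniquely to crystalline operators of the same order, and so act on $\cS$ by composition on the right. The relations of Cartan calculus have order at most $2<p$, so they still hold. In particular $\cS$ is a bounded complex of locally free $\cD$-modules. Furthermore
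\begin{equation}\label{eqn:zeta}
[d,h_v]=\cL_v^p-\cL_{v^p}=\zeta(v)
\end{equation}
as crystalline operators. Indeed, the last two terms have the same symbol of order $p$, and both act by zero on sections.

Let $\overline\cS$ be the quotient of $\cS$ by the subcomplex $\sum_{v\in\cF}(\cS\, i_v+\cS\,\cL_v)$. Give $\cY_0=\cO\otimes_{\cO'}\cY$ its canonical connection. Then $\Hom_\cD(\cS,\cY_0)=B_+$, and $\Hom_\cD(\overline\cS,\cY_0)$ is the subcomplex of basic sections.

\begin{lem}\label{lem:spencer}
The projection $\cS\to\overline\cS$ is a quasi-isomorphism.
\end{lem}
\begin{proof}
Take a local commuting frame $v_1,\dots,v_r$ dual to $dx_1,\dots,dx_r$. Let $W\subseteq\cB_+$ be the common kernel of the $i_{v_i}$. Then
$$\cB_+=\Lambda(dx_1,\dots,dx_r)\otimes W,\qquad d=\sum_i dx_i\wedge\cL_{v_i}+d_0,$$
where the $\cL_{v_i}$ and $d_0$ act on the factor $W$. Hence $\cS$ is the total complex of the Koszul complex of the commuting operators $\cL_{v_i}$ on $(\cD\otimes W^*,d_0)$. Their symbols $v_1,\dots,v_r$ form a regular sequence in $\Sym TU_P$. So this Koszul complex is a resolution of the quotient of $\cD\otimes W^*$ by their images, which is $\overline\cS$.
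\end{proof}

Let $\cE=\cD\otimes_{\cO'}\Lambda$ be the differential graded algebra in which the differential of $v'$ is $\zeta(v)$. By \eqref{eqn:pth}, the operators $\iota_v$ descend to $\overline\cS$, and there they are $\cO'$-linear in $v'$. They anticommute. The projection $\cS\to\overline\cS$ intertwines $h_v$ with $-\iota_v$. So by \eqref{eqn:zeta}, the operators $-\iota_v$ make $\overline\cS$ a differential graded $\cE$-module. Since $\zeta(v)$ acts by zero on $\cY_0$, this sheaf is also an $\cE$-module, on which $\cF'$ acts by zero.

\begin{lem}\label{lem:injective}
There is a quasi-isomorphism of differential graded $\cE$-modules $\cY_0\to\cJ$, where $\cJ$ is in nonnegative degrees and its terms are injective $\cD$-modules.
\end{lem}
\begin{proof}
Let $C$ be a differential graded $\cE$-module in nonnegative degrees. As a complex of $\cD$-modules, it embeds in a complex $J$ of injectives in nonnegative degrees. By adjunction, $C$ embeds in the $\cE$-module $\Hom_\cD(\cE,J)$. This module is again in nonnegative degrees, and its terms are injective over $\cD$. Apply this construction to $\cY_0$ and to the successive cokernels, and take the total complex.
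\end{proof}

Put $\cR=\Hom_\cD(\overline\cS,\cJ)$ and $\cR_+=\Hom_\cD(\cS,\cJ)$. We have morphisms
$$B_+\longrightarrow\cR_+\longleftarrow\cR .$$
The first is a quasi-isomorphism because $\cS$ is locally free. The second is injective, and is a quasi-isomorphism by Lemma \ref{lem:spencer}. Basic sections of $B_+$ are mapped into $\cR$.

Let $v'$ act on $\cR$ by the graded commutator of its actions on $\overline\cS$ and $\cJ$. Since $\cD$-linear maps commute with $\zeta(v)$, this operator anticommutes with the differential. So $\cR$ is a complex of $\Lambda$-modules. On basic sections $v'$ acts as $\iota_v$, up to sign.

For a fixed $v$, the same formula defines an operator on $\cR_+$, using $h_v$ on $\cS$. It extends both the action of $v'$ on $\cR$ and, up to sign, the operator $h_v$ on $B_+$. By Lemma \ref{lem:BK}, $\Lambda$ acts on $\cH(\cR)=\cB'\otimes\cY$ by contractions. Locally we therefore have an isomorphism of $\Lambda$-modules
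\begin{equation}\label{eqn:cofree}
\cH(\cR)\simeq\Hom_{\cO'}(\Lambda,W_0),\qquad W_0=\Lambda^\bullet(\cB^1_\cF)'\otimes\cY .
\end{equation}

Let $\Lambda^{>j}$ be the ideal generated by products of $j+1$ elements of $\cF'$. Define
$$\cM_0=\Hom_{\cO'}(\Lambda^{>j},\cR)\otimes\Sym\cF'^*,\qquad\text{with differential}\quad d+\sum_it_i\,[v_i',\,\cdot\,],$$
where $(t_i)$ is the basis dual to $(v_i')$, placed in degree $2$. Restriction of the action to $\Lambda^{>j}$ gives a morphism
$$\cR\to\Hom_\Lambda(\Lambda^{>j},\cR)\subseteq\cM_0,$$
which vanishes on the image of $G$.

The filtration of $\cM_0$ by the degree in $t$ is finite in each total degree. The second page of its spectral sequence is $\mathcal Ext_\Lambda(\Lambda^{>j},\cH(\cR))$, computed by the Koszul resolution. By \eqref{eqn:cofree}, this page is concentrated in $t$-degree $0$, where it is locally $\Hom_{\cO'}(\Lambda^{>j},W_0)$. Hence $\cH(\cR)\to\cH(\cM_0)$ is surjective. Its kernel is the annihilator of $\Lambda^{>j}$, which in degree $m$ is $(I^{m-j}\cB^m)'\otimes\cY$.

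Finally, let $\cM$ be the pushout of $\cR_+\leftarrow\cR\to\cM_0$. Since $\cR\to\cR_+$ is an injective quasi-isomorphism, so is $\cM_0\to\cM$. The composite $B_+\to\cR_+\to\cM$ thus has properties 1 and 2. The operators $i_a$ commute in the graded sense with $d$, $i_v$, $\cL_v$ and $\iota_v$, so they act at every step of the construction.
\end{proof}

\subsection{Invariance of the residue}

Let $\Omega^w_{\mathrm{cl}}$ be the sheaf of closed $w$-forms on $P$. It maps to $\Omega^w$ in two ways, by the inclusion and by the Cartier operator. Applying $\cH^\delta_Y$, we get two maps $\Omega^w_{\mathrm{cl}}\otimes\cY\to\Omega^w\otimes\cY$.

\begin{theorem}\label{thm:cartier}
Under assumption \eqref{eqn:j}, there is a class in $H^\ell_{S_P}(P,\Omega^w_{\mathrm{cl}}\otimes\cY)$ which is sent to $\rho$ both by the inclusion and by the Cartier operator.
\end{theorem}
\begin{proof}
For a complex $C$ with operators $i_a$, let $\tau_{\ge m}C=(C^m/dC^{m-1}\to C^{m+1}\to\cdots)$. Let $k[s]_i$ be the space of homogeneous polynomials of degree $i$. We define
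$$Q(C)=\bigoplus_i\tau_{\ge w-i}C\otimes k[s]_i,\qquad K_m'(C)=\bigoplus_i\cH^{m-i}(C)\otimes k[s]_i .$$
The first is a quotient complex of $\widetilde C$. The second has differential $\kappa$, and $K'_w(C)$ is a subcomplex of $Q(C)$. The truncations $\tau_{\le m-i}$ give an exhaustive increasing filtration of $Q(C)$, whose graded pieces are quasi-isomorphic to the $K'_m(C)$ with $m\ge w$.

By \eqref{eqn:cartier} and Theorem \ref{thm:quotient}.2,
$$K'_m(B)=(K_m)'\otimes\cY,\qquad K'_m(\cM)=(K_m/I^{m-j}K_m)'\otimes\cY .$$
For $m\ge w$, assumption \eqref{eqn:j} gives $m-j>q+\delta$. So $I^{m-j}K_m$ is acyclic by Lemma \ref{lem:koszul}. It follows that
$$K'_w(B)\to K'_w(\cM)\qquad\text{and}\qquad Q(B)\to Q(\cM)$$
are quasi-isomorphisms over $U_P$. Lemma \ref{lem:koszul} also shows that the vertical maps of the following commutative diagram on $P$ are quasi-isomorphisms:
$$\begin{array}{ccccccc}
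\Omega^w[-w]\otimes\cY&\longleftarrow&\Omega^{\ge w}\otimes\cY&\longrightarrow&\tau_{\ge w}\Omega\otimes\cY&\longleftarrow&\cH^w(\Omega)[-w]\otimes\cY\\[2pt]
\downarrow&&\downarrow&&\downarrow&&\downarrow\\[2pt]
K_w\otimes\cY&\longleftarrow&\Fil^w\widetilde B&\longrightarrow&Q(B)&\longleftarrow&K'_w(B).
\end{array}$$
The cocycle $z$ is defined in each complex of the second row. We compare its localisations.

Let $\rho_{\mathrm{dR}}$ be its localisation in $\Fil^w\widetilde B$ by the subcomplex $I^w\widetilde B$. Its image in the first column is $\rho$. Let $\beta$ be given by Theorem \ref{thm:primitive}. Since $\beta$ lies in the acyclic complex $I^w\widetilde B_+$, Lemma \ref{lem:poincare} gives
$$\rho_{\mathrm{dR}}=[z,0]_{\Fil^w\widetilde B_+/I^w\widetilde B_+}=[z,\beta]_{\Fil^w\widetilde B_+}.$$
The coefficients of $\beta$ lie in $G$, so by Theorem \ref{thm:quotient}.1 the image of $\beta$ in $Q(\cM)$ is zero. Hence the image of $\rho_{\mathrm{dR}}$ in the third column is $[z,0]_{Q(\cM)}$.

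This is also the image of the class $[z,0]_{K'_w(\cM)}$ of the fourth column. Since $\varphi$ has coefficients in $\F_p$ and $[Y]$ is fixed by the Cartier operator, the isomorphism $K'_w(B)\simeq(K_w)'\otimes\cY$ sends $z$ to $z'$. So $[z,0]_{K'_w(\cM)}$ is the localisation of $z'$ by $(I^{w-j}K_w)'\otimes\cY$. This acyclic complex contains $(I^wK_w)'\otimes\cY$, and therefore the class is $\rho'$, the transport of $\rho$ along Frobenius.

We have shown that $\rho_{\mathrm{dR}}$ and $\rho'$ have the same image in $\mathbb H^*_{S_P}(P,\tau_{\ge w}\Omega\otimes\cY)$. The sequence of complexes of locally free $\cO'$-modules
$$0\to\Omega^w_{\mathrm{cl}}[-w]\to\Omega^{\ge w}\oplus\cH^w(\Omega)[-w]\to\tau_{\ge w}\Omega\to0$$
remains exact after tensoring with $\cY$. Its long exact sequence gives the required class.
\end{proof}

\begin{cor}\label{cor:Fp}
Under assumption \eqref{eqn:j}, one has $c(E,\varphi,Z,V)\in\F_p$ for every irreducible subvariety $V\subseteq M$ of dimension $\ell$.
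\end{cor}
\begin{proof}
Call a class in $H^m(P,\Omega^m)$ \emph{fixed} if it is the image of a single class of $H^m(P,\Omega^m_{\mathrm{cl}})$ under both the inclusion and the Cartier operator. Fundamental classes and their pull-backs are fixed, and so are products of fixed classes.

For locally free $W$ there is a natural map $H^\ell(P,\cH^\delta_Y(W))\to H^w(P,W)$. We apply it to the component supported in $f^{-1}Z$ of the class of Theorem \ref{thm:cartier}. By Proposition \ref{prop:splitting}, we find that $f^*\rho_Z\cup[Y]$ is fixed. Hence so is
$$f^*\rho_Z\cup f^*[V]\cup[Y]=\pm\,c(E,\varphi,Z,V)\deg(Y/M)\,[\mathrm{pt}].$$
In top degree every form is closed. The Cartier operator is $p^{-1}$-linear and fixes $[\mathrm{pt}]$. Thus $c(E,\varphi,Z,V)\deg(Y/M)\in\F_p$, and the degree is prime to $p$ by Proposition \ref{prop:flag}.
\end{proof}

\section{Return to characteristic zero}\label{sec:char0}

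\subsection{Rationality and algebraicity}

\begin{proof}[Proof of Theorem \ref{thm:bundles}]
By linearity, we can suppose that $\varphi$ has integer coefficients and that $\gamma$ is the class of an irreducible subvariety $V$. By Proposition \ref{prop:comparison}, we have to study the number $c=c(E,\varphi,Z,V)$.

Choose a finitely generated subring $R\subseteq\C$ which contains $c$ and over which all the data are defined. These are $M$, $S$, $Z$, $\cF$, $E$, the connection, $V$, a point of $M$, and in the normal case the isomorphism $E_{|U}\simeq N$. After enlarging $R$, we can suppose that all geometric fibers satisfy the standing assumptions of Section \ref{sec:residues}, that the two fundamental classes and the equality \eqref{eqn:c} are defined over $R$, and that the primes $p\le\max(\ell,e,2)$ are invertible. The construction of $\rho_\varphi(E)$ commutes with base change, because the complexes of Lemma \ref{lem:koszul} are locally split. Fundamental classes specialise to fundamental classes by \eqref{eqn:fundamental}. So every homomorphism from $R$ to an algebraically closed field sends $c$ to the number \eqref{eqn:c} of the corresponding fiber.

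\begin{enumerate}
\item By Corollary \ref{cor:Fp}, every homomorphism $R\to\overline\F_p$ sends $c$ into $\F_p$. By Chevalley's theorem, the image of $\Spec R$ contains a nonempty open subset of $\Spec\Z[c]$. All closed points of this open subset therefore have a prime residue field. This is impossible if $c$ is transcendental. So $c$ is algebraic, and its minimal polynomial splits into linear factors modulo almost every prime. By Kronecker's theorem, which is a special case of Chebotarev's density theorem, this polynomial has degree $1$.

\item We use the usual rigidity argument, cf.~\cite{Hei}. Suppose that $c$ is transcendental. Then it is nonconstant on some holomorphic disc $\Delta$ in $(\Spec R)(\C)$. On the total space of the family over $\Delta$, the foliation has codimension $q+1<\ell$. After shrinking $\Delta$, we can therefore choose a connection $\nabla$ on the total space such that $\varphi(\nabla)$ is supported in disjoint neighbourhoods of $Z$ and $S\setminus Z$. The part supported near $Z$ is a closed form, whose integral over $V_t$ is $\pm c(t)$ for each $t\in\Delta$. The cycles $V_t$ are homologous, so $c(t)$ is constant. This is a contradiction.\qedhere
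\end{enumerate}
\end{proof}

\subsection{Optimality of the bound}\label{sec:examples}

Let $g=\ell-2$, and let $A=\C^g/(\Z^g+i\Z^g)$, with coordinate $u=x+iy$. For a symmetric integer matrix $H$, let $L_H\to A$ be the quotient of $\C^g\times\C$ by the transformations
$$(u,w)\mapsto\big(u+a+ib,\ w\exp(-2\pi i\,b^THu+\pi\,b^THb)\big),\qquad a,b\in\Z^g .$$
Fix two such matrices $H_1,H_2$, a real number $\lambda>0$, and a subspace $\Xi\subseteq\ker(H_1-\lambda H_2)$. On $L_{H_1}\oplus L_{H_2}$ we have the vector field $v=\lambda w_1\partial_{w_1}+w_2\partial_{w_2}$. For $\xi\in\Xi$, the above transformations send the constant vector field $\partial_\xi$ to $\partial_\xi-2\pi i(b^TH_2\xi)\,v$. So $v$ and the $\partial_\xi$ generate a foliation $\cF$ of codimension $\ell-1-\dim\Xi$. It extends to the projective completion $M$ of $L_{H_1}\oplus L_{H_2}$, which has dimension $\ell$. The zero section $Z$ is a connected component of its singular set.

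\begin{prop}\label{prop:example}
Let $\chi(t_1,t_2)=\det(t_1H_1+t_2H_2)$. Then $\Res_{c_1^\ell}(\cF,Z)$ is equal to
$$F(\lambda)=(\ell-1)!\left(\int_{-\lambda}^1\chi(1,t)\,dt+\int_{-1/\lambda}^1\chi(t,1)\,dt\right).$$
\end{prop}
\begin{proof}
For $m=1,2$, the form $\alpha_m=\frac{dw_m}{2\pi i\,w_m}+y^TH_m\,du$ is globally defined. We have $d\alpha_m=-\eta_m$, where $\eta_m=dx^T\wedge H_m\,dy$. The form $\alpha_1-\lambda\alpha_2$ vanishes on $\cF$. Near $Z$ one has $\det N=L_{H_1}\otimes L_{H_2}$, and the section $w_1w_2$ is parallel along the leaves.

Choose smooth real functions $t_1,t_2$ of the norms of $w_1$ and $w_2$, such that $t_m=1$ near $\{w_m=0\}$ and $\lambda t_1+t_2=0$ outside a compact neighbourhood of $Z$. Then
$$\nabla(w_1w_2)=2\pi i\,(t_1\alpha_1+t_2\alpha_2)\otimes w_1w_2$$
defines a smooth connection of type $(1,0)$, which extends the Bott connection outside this neighbourhood. Its Chern form is $t_1\eta_1+t_2\eta_2-dt_1\wedge\alpha_1-dt_2\wedge\alpha_2$. We integrate its $\ell$-th power first over $A$ and the arguments of $w_1,w_2$. Since $\int_A(t_1\eta_1+t_2\eta_2)^g=g!\,\chi(t_1,t_2)$, the residue is
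$$\ell!\int\chi(t_1,t_2)\,dt_1\wedge dt_2,$$
where the integral is over the triangle $t_1\le1$, $t_2\le1$, $\lambda t_1+t_2\ge0$. The integrand has the primitive $\frac1\ell\chi\cdot(t_1dt_2-t_2dt_1)$, which vanishes on the third side. The formula follows from Stokes' theorem.
\end{proof}

\begin{ex}
For $H_1=\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$, $H_2=\mathrm{Id}$, $\lambda=\sqrt2$ and $\dim\Xi=1$, one has $\chi=t_2^2-2t_1^2$ and $F(\lambda)=-8-6\sqrt2$. This is Example \ref{ex:intro}.
\end{ex}

\begin{proof}[Proof of Theorem \ref{thm:main}.3]
By taking a product with $\mathbb P^{n-\ell}$ in the direction of the leaves, we can suppose that $n=\ell$. Let $m=\ell-q-1$. The inequality $\ell\le2q$ means that $2m\le g$. Let $H_2=\mathrm{Id}$, and let $H_1$ be the direct sum of $m$ copies of $\left(\begin{smallmatrix}4&1\\1&2\end{smallmatrix}\right)$ and of a zero block. Put $\lambda_\pm=3\pm\sqrt2$. With $\lambda=\lambda_+$ and $\Xi=\ker(H_1-\lambda H_2)$, the foliation has codimension $q$.

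The function $F$ is a Laurent polynomial with rational coefficients, and
$$F'(t)=(\ell-1)!\,(t^2-6t+7)^m\,(-t)^{g-2m}\,\big(1-(-t)^{-\ell}\big).$$
This derivative does not vanish for $\lambda_-<t<\lambda_+$. So $F(\lambda_+)$ is different from its Galois conjugate $F(\lambda_-)$, and is therefore irrational.
\end{proof}

\end{document}
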